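\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lie}{\mathfrak}
\newcommand{\tG}{\widetilde G}
\newcommand{\cm}[2]{[\![#1,#2]\!]}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

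\title[Toledo invariants in symplectic lattices]{Toledo invariants of surface group representations in lattices of $\Sp(2n,\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By gluing Fuchsian pieces along curves whose holonomy has repeated eigenvalues, we study the Toledo invariants of the representations of a closed surface group of given genus in a given lattice of $\Sp(2n,\RR)$, $n\ge2$. In every genus and every lattice, each even integer allowed by the Milnor--Wood inequality is attained by a Zariski dense representation. For $\Sp(2n,\ZZ)$ the odd integers are attained as well, while for subgroups of the theta group they are not. In particular, $\Sp(2n,\ZZ)$ contains Zariski dense maximal surface groups of every genus $g\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

A representation of the fundamental group of a closed oriented surface of genus $g\ge2$ in $\Sp(2n,\RR)$ defines a flat symplectic vector bundle. The first Chern class $\tau$ of this bundle is called the Toledo invariant. It satisfies the Milnor--Wood inequality $|\tau|\le n(g-1)$, proved by Milnor \cite{mi} for $n=1$ and in \cite{tu,dt} in general, and every integer in this range occurs. Representations with $|\tau|=n(g-1)$ are called maximal. They are discrete and faithful \cite{biw,bilw}, and their connected components have been counted by means of Higgs bundles \cite{ggm}.

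Much less is known about the values of $\tau$ when the representation is required to take values in a prescribed lattice $\Gamma$. For $n=1$ most values are lost: $\tau$ vanishes if $\Gamma$ is not cocompact, and also if $\Gamma$ is a surface group of genus larger than $g$. Representations in $\Sp(2n,\ZZ)$ which come from surface bundles are far from maximal \cite{ko}. On the other hand, Toledo found maximal representations in $\Sp(4k,\ZZ)$ (see \cite{bilw}). The closest earlier result is due to Audibert \cite{au}, who showed that every lattice of $\Sp(2n,\RR)$ not commensurable with $\Sp(4k+2,\ZZ)$ contains the image of a Zariski dense maximal representation. There the genus is not prescribed. The construction starts from a diagonally embedded Fuchsian group, and the excluded lattices contain no such group. Over the field $\QQ$, and for $n=1$, a related realization problem is studied in \cite{dj}.

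In this paper we fix both the lattice and the genus, and assume $n\ge2$. We prove that every even integer satisfying the Milnor--Wood inequality is the Toledo invariant of a Zariski dense representation in $\Gamma$, however large the covolume of $\Gamma$ may be (see Theorem \ref{thm:main}). For $\Gamma=\Sp(2n,\ZZ)$ the odd integers occur too, so the inequality is the only restriction. For finite index subgroups of the theta group, such as the principal congruence subgroups of even level, exactly the even integers occur (see Theorem \ref{thm:integral}).

The construction rests on a simple observation. A hyperbolic element $x$ of an arithmetic Fuchsian group is seldom conjugate to its inverse, but a conjugacy between $x\oplus x$ and its inverse in $\Sp(4)$ only requires a solution of one quadratic equation in four variables. For a suitable sequence of one-holed tori, lying deeper and deeper in the Fuchsian group, this equation has solutions with bounded denominators. This gives a few representations of genus two and three, from which we assemble all the others. Zariski density is then obtained by bending in the sense of Johnson and Millson \cite{jm}, a technique applied to maximal representations in \cite{bilw,au}.

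As an application, every lattice contains a Zariski dense maximal surface group of genus two if $n$ is even, and of genus three if $n$ is odd, and $\Sp(2n,\ZZ)$ contains one of every genus (see Corollary \ref{cor:maximal}). This covers the lattices excluded in \cite{au}. It also shows that the least genus of a surface subgroup stays bounded along every tower of lattices in $\Sp(2n,\RR)$. We refer to \cite{bw} for this question, and to \cite{lr,g2} for surface groups of fixed genus in lattices of special linear groups. The same representations give a proof of Deligne's theorem \cite{de} for these lattices which does not use the congruence subgroup property (see Corollary \ref{cor:deligne}).

We do not determine the odd values of $\tau$ for the remaining lattices, for instance the principal congruence subgroups of odd level greater than one.

\section{The Toledo invariant}\label{sec:toledo}

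For a $2\times2$ matrix $x$ let $\bar x=\tr(x)-x$. This is the adjoint of $x$ for the area form of $\RR^2$. For an $n\times n$ matrix $M$ with entries in $M_2(\RR)$, put $(M^*)_{ij}=\overline{M_{ji}}$. Then
$$
G_n=\{M \mid M^*M=1\}=\Sp(2n,\RR)
$$
is the symplectic group of the orthogonal sum $V=V_1\oplus\dots\oplus V_n$ of $n$ planes. Let $\tG_n$ be its universal cover, and let $z$ be the generator of the kernel of $\tG_n\to G_n$ determined by $\det:\U(n)\to\U(1)$. The block sum lifts to a homomorphism $\oplus:\tG_m\times\tG_n\to\tG_{m+n}$, with $z\oplus1=1\oplus z=z$. The group $G_n$ acts on $\tG_n$ by conjugation. For $a,b\in G_n$ we write $[a,b]=aba^{-1}b^{-1}$, and we denote by $\cm ab\in\tG_n$ the commutator of any lifts of $a$ and $b$. We have
\begin{equation}\label{eq:comm}
\cm a{bb'}=\cm ab\cdot b\,\cm a{b'}\,b^{-1}.
\end{equation}

\begin{defn}
A \emph{representation of genus $g$} in a subgroup $\Gamma\subset G_n$ is a tuple $\rho=(a_1,b_1,\dots,a_g,b_g)$ of elements of $\Gamma$ with $\prod_i[a_i,b_i]=1$. Its \emph{Toledo invariant} is the integer $\tau$ such that
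$$
\cm{a_1}{b_1}\cdots\cm{a_g}{b_g}=z^\tau .
$$
\end{defn}

The reversed tuple $(b_g,a_g,\dots,b_1,a_1)$ has the same image and invariant $-\tau$, so it is enough to realize $\tau$ up to sign. For $g\ge1$ one has the Milnor--Wood inequality \cite{mi,tu,dt}
\begin{equation}\label{eq:mw}
|\tau|\le n(g-1).
\end{equation}

The centre of $\tG_1$ is generated by a lift $w$ of $-1$ with $w^2=z$. A hyperbolic element $x\in G_1$ can be written uniquely as $\pm\exp\xi$ with $\xi\in\lie{sl}(2,\RR)$. We put $\hat x=\exp\xi\in\tG_1$. Every lift of $x$ has the form $w^k\hat x$, where $k$ is even if $\tr x>0$ and odd if $\tr x<0$. We say that $c\in G_2$ \emph{reverses} $x$ if
$$
c(x\oplus x)c^{-1}=(x\oplus x)^{-1}.
$$

\begin{lem}\label{lem:lift}
If $c$ reverses $x$ and $X=w^k\hat x$, then $c(X\oplus X)c^{-1}=z^{2k}(X\oplus X)^{-1}$.
\end{lem}

\begin{proof}
Conjugation by $c$ sends $\xi\oplus\xi$ to its negative, so it inverts $\hat x\oplus\hat x$. The element $w\oplus w$ lifts $-1\in G_2$, hence it is central, and its square is $z^2$.
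\end{proof}

\section{Lattices in the symplectic group}\label{sec:lattices}

Let $F\subset\RR$ be a totally real number field, with ring of integers $\cO_F$. Let $D$ be a quaternion algebra over $F$ which is split at the given real place and ramified at the other real places. Fix an identification $D\otimes_F\RR=M_2(\RR)$ and an $\cO_F$-order $\cO\subset D$. Inequalities between elements of $F$ refer to the given place unless we say otherwise. We write $\nrd x=x\bar x$, and call $x$ \emph{pure} if $\bar x=-x$. Set
$$
\U_n(D)=G_n\cap M_n(D),\qquad \U_n(\cO)=G_n\cap M_n(\cO),\qquad \cO^1=\U_1(\cO).
$$
The group $\U_n(\cO)$ is a lattice, and it is commensurated by $\U_n(D)$. For $\cO=M_2(\ZZ)$ it is $\Sp(2n,\ZZ)$.

For $n\ge2$, every lattice of $G_n$ is commensurable with some $\U_n(\cO)$, after applying an automorphism of $G_n$. Indeed, by Margulis' arithmeticity theorem and the classification of forms of $\Sp(2n)$, it comes from a hermitian form over such an algebra $D$, definite at the other real places (see \cite{wm}). After scaling, the diagonal coefficients of this form are positive at those places. They are then reduced norms, so the form is the standard one.

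\begin{lem}\label{lem:denom}
Let $\Gamma\subset\U_n(\cO)$ be a subgroup of finite index and let $N\ge1$ be an integer. There is a finite index subgroup $\Lambda\subset\cO^1$ such that
$$
f(x_1\oplus\dots\oplus x_n)f^{-1}\in\Gamma
$$
for all $x_1,\dots,x_n\in\Lambda$ and all $f\in\U_n(D)$ with $Nf\in M_n(\cO)$.
\end{lem}

\begin{proof}
For such an $f$, the matrix $Nf^{-1}=Nf^*$ is also integral. So $f^{-1}\cO^n$ lies between $N\cO^n$ and $N^{-1}\cO^n$, which leaves finitely many possibilities. Hence these elements $f$ lie in finitely many cosets $\U_n(\cO)f$, and therefore in finitely many cosets $\Gamma f_i$. The group $\Gamma\cap\bigcap_i f_i^{-1}\Gamma f_i$ has finite index in $\U_n(\cO)$. It thus contains $\Lambda\oplus\dots\oplus\Lambda$ for some $\Lambda$ of finite index.
\end{proof}

The \emph{theta group} $\Gamma_\vartheta\subset\Sp(2n,\ZZ)$ consists of the matrices $\sm PQRS$, written in a standard symplectic basis, such that $PQ^t$ and $RS^t$ have even diagonal entries. It contains the principal congruence subgroup of level two. We can now state our results.

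\begin{thm}\label{thm:main}
Let $n\ge2$, $g\ge2$, and let $\Gamma$ be any lattice in $\Sp(2n,\RR)$. Every even integer $\tau$ with $|\tau|\le n(g-1)$ is the Toledo invariant of a representation of genus $g$ in $\Gamma$ with Zariski dense image.
\end{thm}

\begin{thm}\label{thm:integral}
Let $n\ge2$ and $g\ge2$. The set of Toledo invariants of representations of genus $g$ in $\Gamma$ is
\begin{itemize}
\item[(i)] $\{\tau\in\ZZ : |\tau|\le n(g-1)\}$, if $\Gamma=\Sp(2n,\ZZ)$;
\item[(ii)] $\{\tau\in2\ZZ : |\tau|\le n(g-1)\}$, if $\Gamma$ has finite index in $\Gamma_\vartheta$.
\end{itemize}
In both cases every value is attained by a Zariski dense representation.
\end{thm}

The proofs are completed in Sections \ref{sec:even} and \ref{sec:odd}. An automorphism of $G_n$ changes $\tau$ at most by a sign, and in Theorem \ref{thm:main} we may shrink $\Gamma$. So from now on $\Gamma$ is a finite index subgroup of $\U_n(\cO)$.

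\section{Sums and splices of representations}\label{sec:splice}

We use two operations. The \emph{sum} $\rho\oplus\rho'$ of two representations of the same genus is formed entry by entry. Its Toledo invariant is $\tau+\tau'$. Next, let
$$
\rho=(a,b,a_2,b_2,\dots,a_g,b_g),\qquad \rho'=(a,b',a'_2,b'_2,\dots,a'_{g'},b'_{g'})
$$
be representations in the same group, with the same first entry. Their \emph{splice} is
$$
\rho*\rho'=(a,\,bb',\;ba_2'b^{-1},\dots,bb'_{g'}b^{-1},\;a_2,\dots,b_g).
$$
By (\ref{eq:comm}), it is a representation of genus $g+g'-1$ with Toledo invariant $\tau+\tau'$. Thus both sides of (\ref{eq:mw}) are additive under each operation, as long as $\tau$ and $\tau'$ have the same sign.

To obtain Zariski density later, we keep track of the groups on the two sides of the curve $a$, namely
$$
H(\rho)=\langle a,a_2,b_2,\dots,a_g,b_g\rangle,\qquad H'(\rho)=b^{-1}H(\rho)b .
$$
The surface relation gives $bab^{-1}\in H(\rho)$, so both groups contain $a$. In this section and the next, eigenspaces, Zariski closures and Lie algebras are taken over $\CC$.

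Call $a\in G_n$ \emph{admissible} if it is diagonalizable over $\RR$ and its set of eigenvalues is either $\{\lambda^{\pm1}\}$ with $|\lambda|>1$, or $\{\lambda^{\pm1},\mu^{\pm1}\}$ with $\lambda$ and $\mu$ multiplicatively independent. Let $V(\nu)$ be the eigenspace for an eigenvalue $\nu$. Then the $\nu^2$-eigenspace of $\Ad(a)$ on $\lie{sp}(V)=\Sym^2V$ is $\Sym^2V(\nu)$.

\begin{defn}
Let $a$ be admissible. A group containing $a$ is \emph{nondegenerate} if, for each eigenvalue $\nu$ of $a$, the Lie algebra of its Zariski closure contains an element of $\Sym^2V(\nu)$ of rank $\dim V(\nu)$. A representation $\rho$ with first entry $a$ is \emph{nondegenerate} if $H(\rho)$ and $H'(\rho)$ are.
\end{defn}

We say that $(a,h)$ is a \emph{split pair} if $V$ is an orthogonal sum of symplectic planes preserved by $a$ and $h$, on each of which $a$ and $h$ generate a Zariski dense subgroup of $\SL(2)$. Note that two hyperbolic elements of $G_1$ without a common eigenline generate a Zariski dense subgroup.

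\begin{lem}\label{lem:nondeg}
Assume that all the first entries below are admissible.
\begin{itemize}
\item[(i)] Sums and splices of nondegenerate representations are nondegenerate. Moreover $H(\rho*\rho')\supset H(\rho)$.
\item[(ii)] A group containing a split pair $(a,h)$ is nondegenerate.
\item[(iii)] If $(a,bab^{-1})$ is a split pair, then $\rho=(a,b,\dots)$ is nondegenerate.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that a group $H\ni a$ preserves each summand of an orthogonal decomposition of $V$, and that its image on each summand is nondegenerate. The Lie algebra $\lie h$ of the Zariski closure of $H$ maps onto the corresponding Lie algebra of each image, equivariantly for $\Ad(a)$. The same then holds for the $\nu^2$-eigenspaces. So a general element of $\lie h\cap\Sym^2V(\nu)$ has full rank on every summand, and $H$ is nondegenerate. This proves (ii) and the assertion on sums.

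For splices, $H(\rho*\rho')$ contains $H(\rho)$, hence $bab^{-1}$, hence $bH(\rho')b^{-1}$. Therefore $H'(\rho*\rho')\supset H'(\rho')$, and (i) follows. For (iii), apply (ii) to the pair $(a,bab^{-1})$ in $H(\rho)$ and to the pair $(a,b^{-1}ab)$ in $H'(\rho)$.
\end{proof}

\section{Bending}\label{sec:bending}

\begin{prop}\label{prop:bend}
Let $\rho=(a,b,a_2,\dots,b_g)$ be a nondegenerate representation in $\Gamma$, and let $x\in\cO^1$ be hyperbolic. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $n\ge2$ and $a=x^{\oplus n}$;
\item[(b)] $n\ge3$ and $a=x^{\oplus(n-1)}\oplus y$ has four distinct eigenvalues, and $H(\rho)$ does not preserve $V_n$.
\end{itemize}
Then there is $u\in\Gamma$ such that $(a,bu,a_2,\dots,b_g)$ is a Zariski dense representation with the same Toledo invariant as $\rho$.
\end{prop}

\begin{proof}
Let $m=n$ in case (a) and $m=n-1$ in case (b), and let $\lambda$ be an eigenvalue of $x$. Let $Z=\SL(V(\lambda))\cong\SL(m,\CC)$. We let it act dually on $V(\lambda^{-1})$, and trivially on $V_n$ in case (b). It is a subgroup of $\Sp(2n,\CC)$ commuting with $a$.

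The algebra $E=F(x)$ is a quadratic extension of $F$, real over the given place and complex over the others. The group $\{M\in M_m(E)\mid M^*M=1,\ \det_EM=1\}$ is an $F$-form of $Z$. It is $\SL(m,\RR)$ at the given place and is compact at the others. By the theorem of Borel and Harish-Chandra, $\Gamma$ meets it in a lattice of $\SL(m,\RR)$, and by Borel's density theorem this lattice is Zariski dense in $Z$ (see \cite{wm}). Since $\SL(m,\RR)$ is connected, $\cm au=1$ for all its elements $u$. So by (\ref{eq:comm}) we may replace $b$ by $bu$ without changing the relation or the Toledo invariant.

For $u\in Z$, let $L_u$ be the Zariski closure of $\langle H(\rho),bu\rangle$, with Lie algebra $\lie l_u$. As $L_u$ is infinite, it equals $\Sp(2n,\CC)$ if and only if it acts irreducibly on $\lie{sp}(2n,\CC)$. By Burnside's theorem this is a Zariski open condition on $u$. It therefore suffices to find one $u\in Z$ which satisfies it.

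Choose a basis $e_1,\dots,e_m$ of $V(\lambda)$ and the dual basis $e'_1,\dots,e'_m$ of $V(\lambda^{-1})$. The elements of $\Sym^2V(\lambda^{\pm1})$ are the matrices $P^+=\sm0P00$ and $Q^-=\sm00Q0$ with $P$ and $Q$ symmetric, and
\begin{equation}\label{eq:jordan}
[[P^\pm,Q^\mp],R^\pm]=(PQR+RQP)^\pm .
\end{equation}
Let $\lie h$ and $\lie h'$ be the Lie algebras of the closures of $H(\rho)$ and $H'(\rho)$. By nondegeneracy we can choose the basis so that $1^+\in\lie h$, and there are invertible $T$ and $S$ with $T^-\in\lie h$ and $S^+\in\lie h'$. By (\ref{eq:jordan}), $(T^j)^-\in\lie h$ for all $j\ge1$. Hence $1^-\in\lie h$, by the Cayley--Hamilton theorem.

Choose $u_0\in Z$ so that $P=u_0^{-1}S(u_0^{-1})^t$ is diagonal with distinct entries. Let $u=u_0o$, where $o$ belongs to the connected group $\SO(P)=\{o\in Z\mid oPo^t=P\}$. The group $L_u$ contains $(bu)^{-1}H(\rho)(bu)=u^{-1}H'(\rho)u$, so $P^+\in\lie l_u$. By (\ref{eq:jordan}), $\lie l_u$ then contains $R^+$, and hence $R^-$, for every diagonal $R$. Thus it contains $\lie{sl}(U_i)$ for $U_i=\langle e_i,e'_i\rangle$, $i\le m$. In case (b) we put $U_n=V_n\otimes\CC$, and $\lie{sl}(U_n)\subset\lie h$ by nondegeneracy. Now
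$$
\lie{sp}(2n,\CC)=\bigoplus_i\lie{sl}(U_i)\oplus\bigoplus_{i<j}U_i\otimes U_j
$$
is a sum of pairwise non-isomorphic irreducible modules for $\bigoplus_i\lie{sl}(U_i)$, and the bracket of $U_i\otimes U_j$ with $U_j\otimes U_l$ is $U_i\otimes U_l$ for distinct $i,j,l$. Therefore
$$
\lie l_u=\bigoplus_{I\in\cP(o)}\lie{sp}(U_I),\qquad U_I=\bigoplus_{i\in I}U_i,
$$
for a partition $\cP(o)$ of $\{1,\dots,n\}$. The group $L_u$ normalizes $\lie l_u$, so it permutes the spaces $U_I$.

Suppose that no $\cP(o)$ is the trivial partition. For each partition $\cP$ which occurs and each permutation $\pi$ of its parts, consider the closed set of those $o$ with $bu_0o\,U_I=U_{\pi(I)}$ for all $I\in\cP$. These finitely many sets cover the irreducible variety $\SO(P)$, so one of them is the whole of it. Comparing with $o=1$, we find that $\SO(P)$ preserves every $U_I$ with $I\in\cP$. But for all $i\ne j$ the Lie algebra of $\SO(P)$ contains a matrix with nonzero $(i,j)$ entry. Hence $1,\dots,m$ lie in a single part of $\cP$. So we are in case (b), and the parts are $\{1,\dots,n-1\}$ and $\{n\}$. They have different sizes, so $H(\rho)$ preserves $V_n$. This is a contradiction.
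\end{proof}

\section{Reversing the boundary of a one-holed torus}\label{sec:tori}

\begin{lem}\label{lem:reverse}
Let $\theta,r\in D$ be pure and invertible, with $r\theta=-\theta r$. Suppose that $s,t\in F[\theta]$ satisfy
\begin{equation}\label{eq:quadric}
\nrd(r)\,(\nrd s+\nrd t)=1 .
\end{equation}
Then
$$
c=\begin{pmatrix}r&0\\0&r\end{pmatrix}\begin{pmatrix}s&t\\-\bar t&\bar s\end{pmatrix}
$$
belongs to $\U_2(D)$ and reverses every hyperbolic element of $G_1\cap F[\theta]$.
\end{lem}

\begin{proof}
Let $M$ be the second factor. Its entries commute with each other, so $M^*M=\nrd s+\nrd t$, and hence $c^*c=1$. For $x\in F[\theta]$, the matrix $M$ commutes with $x\oplus x$, while $rxr^{-1}=\bar x$. Finally $\bar x=x^{-1}$ if $x\in G_1$.
\end{proof}

The point of the next result is that $N$ does not depend on $\Lambda$.

\begin{prop}\label{prop:tori}
There is an integer $N\ge1$ with the following property. Every finite index subgroup $\Lambda\subset\cO^1$ contains hyperbolic elements $A,B$ such that $\tr[A,B]<-2$ and $[A,B]$ is reversed by some $c\in\U_2(D)$ with $Nc\in M_2(\cO)$.
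\end{prop}

\begin{proof}
Choose pure elements $\alpha,r\in\cO$, invertible in $D$, such that $F(\alpha)$ is a field and
$$
\alpha^2>0,\qquad W^2<0,\qquad\text{where }\beta=r\alpha r^{-1},\quad W=\alpha\beta-\beta\alpha .
$$
If $D=M_2(\QQ)$, we take multiples of $\alpha=\sm111{-1}$ and $r=\sm100{-1}$, for which $\alpha^2=2$ and $W^2=-16$. Otherwise $D$ is a division algebra, and we take multiples of pure elements of $D$ close to these two matrices.

The field $F(\alpha)$ is real over exactly one place of $F$. By Dirichlet's unit theorem there is a hyperbolic element $A_0\in\cO^1\cap F(\alpha)$. Write
$$
A_j=A_0^{j!}=u_j+v_j\alpha,\qquad B_j=rA_jr^{-1}=u_j+v_j\beta .
$$
The numbers $u_j,v_j\in F$ have bounded denominators, and $|v_j|\to\infty$. At each finite place $\lie p$ we have $u_j\to1$ and $v_j\to0$, because $\cO_{\lie p}^\times$ is profinite. For any given $\Lambda$, the group $\Lambda\cap r^{-1}\Lambda r$ has finite index in $\cO^1$, so $A_j,B_j\in\Lambda$ for all large $j$.

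We have $\alpha\beta=e+W/2$ with $e\in F$. Expanding $[A,B]=1+(AB-BA)A^{-1}B^{-1}$ gives
$$
[A_j,B_j]=1+\tfrac12v_j^4W^2+v_j^2\theta_j,\qquad
\theta_j=(u_j^2+ev_j^2)W-u_jv_jW(\alpha+\beta).
$$
The element $\theta_j$ is pure, since $W$ is pure and anticommutes with $\alpha$ and $\beta$. Conjugation by $r$ exchanges $\alpha$ and $\beta$, so $r\theta_j=-\theta_jr$. For large $j$ we have $\tr[A_j,B_j]=2+v_j^4W^2<-2$, and consequently $\theta_j^2>0$. Moreover the $\theta_j$ have bounded denominators. By Lemma \ref{lem:reverse}, it remains to solve
\begin{equation}\label{eq:qj}
\nrd(r)\bigl(s_1^2+t_1^2-\theta_j^2(s_2^2+t_2^2)\bigr)=1
\end{equation}
in $F$ for all large $j$, with denominators independent of $j$.

We first solve it locally. The quadratic form in (\ref{eq:qj}) is indefinite at the given real place. At the other real places it is positive definite, since there $\nrd r>0$ and $\theta_j^2<0$. At a prime $\lie p\nmid2\nrd(r)$ there is an integral solution with $s_2=t_2=0$, by Hensel's lemma. Let $\lie p$ be one of the finitely many remaining primes. A regular quaternary form over $F_{\lie p}$ represents every nonzero element, so we can fix a solution of the equation obtained from (\ref{eq:qj}) by replacing $\theta_j^2$ with $W^2$. Since $\theta_j^2\to W^2\ne0$ in $F_{\lie p}$, for large $j$ we have $\theta_j^2=\epsilon_j^2W^2$ with $\epsilon_j$ a $\lie p$-adic unit. Dividing $s_2$ and $t_2$ by $\epsilon_j$ gives a solution of (\ref{eq:qj}).

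Hence there is $N_0$, independent of $j$, such that the form in (\ref{eq:qj}) represents $1$ at every real place and on every $\lie p$-adic completion of the lattice $(N_0^{-1}\cO_F)^4$. A regular quadratic lattice of rank at least four, indefinite at some real place, represents each nonzero number that it represents everywhere locally. This follows from the Hasse--Minkowski theorem and strong approximation \cite[104:3]{om}. So (\ref{eq:qj}) has a solution in $(N_0^{-1}\cO_F)^4$ for all large $j$.
\end{proof}

\section{Even Toledo invariants}\label{sec:even}

Let $N$ be given by Proposition \ref{prop:tori}, and let $\Lambda$ be given by Lemma \ref{lem:denom} for $\Gamma$ and $N^2$. Choose $A,B\in\Lambda$ and $c$ as in Proposition \ref{prop:tori}. Call an element of $G_l$ \emph{standard} if it has the form $f(x_1\oplus\dots\oplus x_l)f^{-1}$, with $x_i\in\Lambda$, $f\in\U_l(D)$ and $N^2f$ integral. Block sums of standard elements are standard, and the standard elements of $G_n$ lie in $\Gamma$.

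Put $\kappa=\cm AB$. Since $\tr[A,B]<-2$, we have $\kappa=w^k\widehat{[A,B]}$ with $k$ odd. By Lemma \ref{lem:lift},
\begin{equation}\label{eq:kappa}
c(\kappa\oplus\kappa)c^{-1}=z^{2k}(\kappa\oplus\kappa)^{-1}.
\end{equation}

\begin{prop}\label{prop:even}
We have $k=\pm1$. For each of the triples
$$
(l,g,\tau)=(1,2,0),\quad(2,2,2k),\quad(2,3,4k),\quad(3,3,6k)
$$
there is a nondegenerate representation of genus $g$ in $G_l$ with Toledo invariant $\tau$, with standard entries, and with first entry $A^{\oplus l}$.
\end{prop}

\begin{proof}
For the first triple take $(A,B,B,A)$. For the second, let $a=A\oplus A$ and $b=B\oplus B$. By (\ref{eq:kappa}), the tuple $(a,b,cac^{-1},cbc^{-1})$ is a representation with invariant $2k$. Since $k$ is odd, (\ref{eq:mw}) forces $k=\pm1$. For the third triple, splice this representation with itself.

For the last one, let $\kappa'=B\kappa B^{-1}$ and $\sigma=(\kappa\kappa')^{-1}$. By (\ref{eq:comm}), $\sigma^{-1}=\cm A{B^2}$. The elements
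$$
X_1=\sigma\oplus\kappa'\oplus\kappa,\qquad
X_2=\kappa\oplus\sigma\oplus\kappa',\qquad
X_3=\kappa'\oplus\kappa\oplus\sigma
$$
of $\tG_3$ satisfy $X_1X_2X_3=1$, because each component of the product is a cyclic permutation of $\kappa\kappa'\sigma$. Now let $a=A\oplus A\oplus A$ and $b=B^2\oplus B\oplus B$. By (\ref{eq:kappa}),
$$
(\sigma\oplus\kappa\oplus\kappa)^{-1}=z^{-2k}\,(1\oplus c)\,\cm ab\,(1\oplus c)^{-1}.
$$
Each $X_i$ is the conjugate of $\sigma\oplus\kappa\oplus\kappa$ by some $p_i\in\U_3(\cO)$, namely $1\oplus B\oplus1$ followed by a permutation of the planes. With $h_i=p_i(1\oplus c)$ we get $X_i^{-1}=z^{-2k}h_i\cm abh_i^{-1}$. Put $f_i=h_3^{-1}h_i$, so that $N^2f_i$ is integral. The relation $X_3^{-1}X_2^{-1}X_1^{-1}=1$ becomes
$$
\cm ab\cdot f_2\cm abf_2^{-1}\cdot f_1\cm abf_1^{-1}=z^{6k},
$$
which is the required representation of genus three.

It remains to check nondegeneracy. In a basis where $A=\sm\lambda00{\lambda^{-1}}$ and $B=(b_{ij})$, we have $\tr[A,B]=2-b_{12}b_{21}(\lambda-\lambda^{-1})^2$. So $b_{12}b_{21}>0$ and $b_{11}b_{22}>0$, and all the entries of $B$ and of $B^2$ are nonzero. Thus $A$ shares no eigenline with $BAB^{-1}$ or with $B^2AB^{-2}$, and Lemma \ref{lem:nondeg} (iii) applies in all four cases.
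\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\tau\ge0$, and it suffices to realize $k\tau$. For even $t$ with $0\le t\le n$, let $\rho_t$ be the sum of $t/2$ copies of the second representation of Proposition \ref{prop:even} and $n-t$ copies of the first. It has genus two and invariant $kt$. If $n$ is odd, let $\rho^\circ$ be the sum of the fourth representation and $(n-3)/2$ copies of the third. It has genus three and invariant $2nk$. All these are nondegenerate representations in $\Gamma$ with first entry $A^{\oplus n}$.

If $n$ is even, then $\tau$ is a sum of $g-1$ even integers $t\in[0,n]$, and we splice the corresponding $\rho_t$. If $n$ is odd, write $\tau=2nj+\tau'$ with $0\le\tau'<2n$, and let $h=g-1-2j$. Then $\tau'$ is even and $\tau'\le nh$. Considering the cases $h=0$, $h=1$ and $h\ge2$, we see that $\tau'$ is a sum of $h$ even integers $t\in[0,n-1]$. We splice the corresponding $\rho_t$ and $j$ copies of $\rho^\circ$.

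In both cases we obtain a nondegenerate representation in $\Gamma$ of genus $g$ and invariant $k\tau$. Proposition \ref{prop:bend} (a) makes it Zariski dense.
\end{proof}

\section{Odd Toledo invariants}\label{sec:odd}

In this section $\cO=M_2(\ZZ)$. We begin by recalling the classical obstruction given by the theta multiplier.

\begin{lem}\label{lem:theta}
Every representation in $\Gamma_\vartheta$ has even Toledo invariant.
\end{lem}

\begin{proof}
Realize $\tG_n$ as the group of pairs $(M,\ell)$, where $M=\sm PQRS$ and $\ell$ is a holomorphic logarithm of $\det(R\Omega+S)$ on the Siegel upper half space. Then $z=(1,\pm2\pi i)$. Let $\vartheta(\Omega)=\sum_{v\in\ZZ^n}\exp(\pi i\,v^t\Omega v)$. For $M\in\Gamma_\vartheta$, the quotient
$$
\chi(M,\ell)=e^{-\ell(\Omega)/2}\,\vartheta(M\Omega)/\vartheta(\Omega)
$$
is a nonzero constant \cite[Ch.~II, \S5]{mu}. So $\chi$ is a character of the preimage of $\Gamma_\vartheta$, and $\chi(z)=-1$. If $z^\tau$ is a product of commutators in this group, then $(-1)^\tau=1$.
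\end{proof}

To get odd values in $\Sp(2n,\ZZ)$, we replace the one-holed torus by an explicit pair of pants. Let
$$
\gamma_1=\begin{pmatrix}5&17\\2&7\end{pmatrix},\quad
\gamma_2=\begin{pmatrix}16&13\\-5&-4\end{pmatrix},\quad
\eta=\begin{pmatrix}2&1\\1&1\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
$$
and put $\gamma=\gamma_1$ and $\delta=\gamma_1\gamma_2$. A direct computation gives
$$
\gamma_2=\eta^{-1}\gamma\eta,\qquad \delta=-\eta^2,\qquad J\eta J^{-1}=\eta^{-1}.
$$
The matrix $\theta=\gamma-6$ satisfies $\theta^2=35$, and it anticommutes with $r=\sm110{-1}$. Equation (\ref{eq:quadric}) holds for $s=5+\theta$ and $t=3$, as it reads $(-1)(-10+9)=1$. So Lemma \ref{lem:reverse} gives $c\in\Sp(4,\ZZ)$ which reverses $\gamma$, and whose four blocks are nonzero.

The eigenvalues $6+\sqrt{35}$ of $\gamma$ and $-(7+3\sqrt5)/2$ of $\delta$ are units of infinite order in different quadratic fields, so they are multiplicatively independent. The matrices $\gamma_1$ and $\gamma_2$ do not commute. By Galois conjugation they have no common eigenline, so $\langle\gamma_1,\gamma_2\rangle$ is Zariski dense in $\SL(2)$.

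Since $\tr\gamma_i=12$ and $\tr\delta=-7$, we have $\hat\gamma_1\hat\gamma_2=w^k\hat\delta$ for an odd integer $k$, which replaces the $k$ of Section \ref{sec:even}. Put $\gamma_3=J\gamma_1J^{-1}$ and $\gamma_4=J\gamma_2J^{-1}$. Then $\hat\gamma_3\hat\gamma_4=w^k\hat\delta^{-1}$, and therefore
\begin{equation}\label{eq:four}
\hat\gamma_1\hat\gamma_2\hat\gamma_3\hat\gamma_4=z^k .
\end{equation}

\begin{prop}\label{prop:odd}
We have $k=\pm1$, and there are nondegenerate representations of genus two as follows:
\begin{itemize}
\item[(i)] in $\SL(2,\ZZ)$, with $\tau=0$ and with first entry either of $\gamma$, $\delta^{-1}$;
\item[(ii)] in $\Sp(4,\ZZ)$, with $\tau$ either of $k$, $2k$ and with first entry $\gamma\oplus\gamma$;
\item[(iii)] in $\Sp(6,\ZZ)$, with $\tau=3k$ and first entry $\gamma\oplus\gamma\oplus\delta^{-1}$, and such that $H(\rho)$ does not preserve $V_3$.
\end{itemize}
\end{prop}

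\begin{proof}
For (i), take $(\gamma_1,\gamma_2,\gamma_2,\gamma_1)$ and $(\delta^{-1},\gamma_1,\gamma_1,\delta^{-1})$. In both cases $H(\rho)=H'(\rho)=\langle\gamma_1,\gamma_2\rangle$.

For (ii), let $(X_1,X_2,X_3,X_4)$ be one of the quadruples
\begin{gather*}
(\hat\gamma_1\oplus\hat\gamma_1,\ \hat\gamma_2\oplus\hat\gamma_2,\ \hat\gamma_3\oplus\hat\gamma_2^{-1},\ \hat\gamma_4\oplus\hat\gamma_1^{-1}),\\
(\hat\gamma_1\oplus\hat\gamma_1,\ \hat\gamma_2\oplus\hat\gamma_2,\ \hat\gamma_3\oplus\hat\gamma_3,\ \hat\gamma_4\oplus\hat\gamma_4).
\end{gather*}
By (\ref{eq:four}) their products are $z^k$ and $z^{2k}$. All the $\hat\gamma_i$ are conjugate under $\SL(2,\ZZ)$. The element $\hat\gamma\oplus\hat\gamma$ is inverted by $c$, and $\hat\gamma\oplus\hat\gamma^{-1}$ is inverted by the exchange of the two planes. Hence $X_2=b_1X_1^{-1}b_1^{-1}$ and $X_4=b_2X_3^{-1}b_2^{-1}$ for some $b_1,b_2\in\Sp(4,\ZZ)$. Let $x_i\in G_2$ be the image of $X_i$. Then $(x_1,b_1,x_3,b_2)$ is a representation with invariant $k$ or $2k$, respectively. It is nondegenerate by Lemma \ref{lem:nondeg} (iii), since $(x_1,x_2^{-1})$ is a split pair. By (\ref{eq:mw}), $k=\pm1$.

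For (iii), let $\sigma=(\hat\gamma_1\hat\gamma_2)^{-1}=w^{-k}\hat\delta^{-1}$, so that $J\sigma J^{-1}=z^{-k}\sigma^{-1}$. Now put
$$
X_1=\hat\gamma_1\oplus\hat\gamma_2\oplus\sigma,\qquad
X_2=\hat\gamma_2\oplus\sigma\oplus\hat\gamma_1,\qquad
X_3=\sigma\oplus\hat\gamma_1\oplus\hat\gamma_2,
$$
with images $x_i\in G_3$. We have $X_1X_2X_3=1$. Let $c_i\in\Sp(6,\ZZ)$ act by $J$ on the plane where $X_i$ has the entry $\sigma$, and by $(1\oplus\eta)^{-1}c\,(1\oplus\eta)$ on the planes where it has the entries $\hat\gamma_1,\hat\gamma_2$. Then
$$
c_iX_ic_i^{-1}=z^{-k}X_i^{-1}.
$$
The case $i=3$ gives $X_1X_2\cdot c_3X_1X_2c_3^{-1}=z^k$. For $i=1,2$ put $d_i=c_3c_i^{-1}$, so that $d_iX_i^{-1}d_i^{-1}=z^kc_3X_ic_3^{-1}$. Therefore
$$
\cm{x_1}{x_2d_1}\,\cm{x_2}{d_2}
=X_1X_2\cdot d_1X_1^{-1}d_1^{-1}\cdot d_2X_2^{-1}d_2^{-1}=z^{3k},
$$
and $\rho=(x_1,x_2d_1,x_2,d_2)$ is a representation with invariant $3k$.

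The group $H(\rho)$ contains the split pair $(x_1,x_2)$. It also contains $d_2x_2^{-1}d_2^{-1}=c_3x_2c_3^{-1}$. So $H'(\rho)=d_1^{-1}H(\rho)d_1$ contains $c_1x_2c_1^{-1}$, which forms a split pair with $x_1=c_1x_1^{-1}c_1^{-1}$. Thus $\rho$ is nondegenerate. Next, $c_2^{-1}V_3$ has nonzero projection to $V_1$, while $c_3$ preserves $V_1$ and $V_2\oplus V_3$. Hence $d_2\in H(\rho)$ does not preserve $V_3$. Finally, conjugation by $1\oplus\eta\oplus1$ gives the stated first entry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Part (ii) follows from (\ref{eq:mw}), Theorem \ref{thm:main} and Lemma \ref{lem:theta}. For (i), it suffices to realize $k\tau$ for $0\le\tau\le n(g-1)$. Write $\tau=t_1+\dots+t_{g-1}$ with $n\ge t_1\ge\dots\ge t_{g-1}\ge0$.

For $0\le t\le2\lfloor n/2\rfloor$, a sum of $\lceil t/2\rceil$ representations from Proposition \ref{prop:odd} (ii), followed by representations from (i), gives a nondegenerate representation $\rho_t$ of genus two in $\Sp(2n,\ZZ)$. It has invariant $kt$ and first entry $\gamma^{\oplus n}$. If $t_1\le2\lfloor n/2\rfloor$, we splice the $\rho_{t_i}$ and apply Proposition \ref{prop:bend} (a).

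Otherwise $n$ is odd and $t_1=n$. For $t<n$ the last summand of $\rho_t$ comes from (i), so we can choose it to make the first entry $\gamma^{\oplus(n-1)}\oplus\delta^{-1}$. Let $\rho_n$ be the sum of $(n-3)/2$ representations from (ii) with invariant $2k$, and the representation from (iii). It has the same first entry and invariant $kn$, and $H(\rho_n)$ does not preserve $V_n$. By Lemma \ref{lem:nondeg} (i), the splice of $\rho_{t_1},\dots,\rho_{t_{g-1}}$ satisfies the hypotheses of Proposition \ref{prop:bend} (b), and the result follows.
\end{proof}

\section{Maximal representations and central extensions}\label{sec:applications}

Maximal representations are injective \cite{biw}, and we call their images \emph{maximal surface groups}. Taking $\tau=n(g-1)$ in Theorems \ref{thm:main} and \ref{thm:integral} gives the following.

\begin{cor}\label{cor:maximal}
Let $n\ge2$ and $g\ge2$.
\begin{itemize}
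\item[(i)] The group $\Sp(2n,\ZZ)$ contains a Zariski dense maximal surface group of genus $g$.
\item[(ii)] Every lattice of $\Sp(2n,\RR)$ contains a Zariski dense maximal surface group of genus $g$ if and only if $n(g-1)$ is even.
\end{itemize}
\end{cor}

These subgroups have infinite index, since the lattices have property (T) and surface groups do not. Our results can also be read in the universal cover.

\begin{cor}\label{cor:deligne}
Let $n\ge2$, and let $\Delta$ be a finite index subgroup of the preimage in $\tG_n$ of a lattice. For every even $\tau\ne0$, the element $z^\tau$ lies in $[\Delta,\Delta]$, and its commutator length in $\Delta$ is
$$
\bigl\lceil|\tau|/n\bigr\rceil+1 .
$$
If $\Delta$ is the preimage of $\Sp(2n,\ZZ)$, this holds for every $\tau\neq0$.
\end{cor}

\begin{proof}
The image $\Gamma$ of $\Delta$ in $G_n$ is a lattice. The element $z^\tau$ is a product of $g$ commutators in $\Delta$ if and only if there is a representation of genus $g$ in $\Gamma$ with Toledo invariant $\tau$. Now apply (\ref{eq:mw}) and Theorems \ref{thm:main} and \ref{thm:integral}.
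\end{proof}

\begin{rmk}
In particular $z^2$ belongs to every such $\Delta$, so the preimage of a lattice is not residually finite. This last statement is Deligne's theorem \cite{de}, originally deduced from the congruence subgroup property. Corollary \ref{cor:deligne} adds that $z^2$ is a product of two commutators in every $\Delta$.
\end{rmk}

\end{document}
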